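\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, total={6.4in, 9.4in}]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\pibar}{\overline{\pi}}
\newcommand{\gen}[1]{\left\langle #1 \right\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
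\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Abhyankar's Conjecture over Large Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study the étale Galois covers of affine curves over a field $K$ of characteristic $p$ which is not algebraically closed.
  When $K$ is large, we show that every quasi-$p$ group is the group of a geometrically connected étale cover of the affine line defined over $K$.
  More generally, we solve the embedding problems with quasi-$p$ kernel over any affine curve, with no new branch point, under a condition at one point at infinity.
  This condition cannot be removed: we prove that the theorem of Pop and Harbater on these embedding problems extends to a field $K$ if and only if the absolute Galois group of $K$ is a pro-$p$ group.
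\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

Let $K$ be a field of characteristic $p>0$.
A finite group is \emph{quasi-$p$} if it is generated by its Sylow $p$-subgroups.
The group of a geometrically connected étale Galois cover of $\A^1_K$ is always quasi-$p$, because the affine line over an algebraically closed field has no nontrivial connected tame cover.

When $K$ is algebraically closed, the converse was conjectured by Abhyankar \cite{Abh57}.
It was proved by Serre for solvable groups \cite{Ser90} and by Raynaud in general \cite{Ray94}, and Harbater treated all affine curves \cite{Har94}.
Pop and Harbater then proved a stronger statement: for the fundamental group of an affine curve, every finite embedding problem with quasi-$p$ kernel has a surjective solution \cite{Pop95,Har03a}.

When $K$ is \emph{large}, for example henselian or pseudo algebraically closed, every finite group is the group of a geometrically connected branched cover of $\PP^1_K$, and finite split embedding problems over $K(x)$ are solvable \cite{Har87,Pop96,HS05}.
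One can also prescribe a fiber \cite{CT00,MB01}; see \cite{Deb26} for a recent survey.
These constructions introduce many branch points.

The two theories have remained separate.
Covers of the affine line over small fields are known for special families of groups, mostly from explicit equations; see \cite{HOPS18}.
For a general quasi-$p$ group, Raynaud's proof goes through the semistable reduction of a cover in characteristic zero.
It yields a cover over an uncontrolled finite field, and so says nothing about a field such as $\F_p((s))$.
To our knowledge, the following question has not been answered:

\begin{question}
  \label{qn:main}
  Does Abhyankar's conjecture for the affine line hold over every large field of characteristic $p$?
  Over which fields does the theorem of Pop and Harbater hold?
\end{question}

We answer both parts.
In the statement below, curves are smooth and geometrically connected, and a solution of an embedding problem is \emph{regular} if its geometric monodromy group contains the kernel.

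\begin{theorem}
  \label{thm:main}
  Let $K$ be a field of characteristic $p$.
  \begin{enumerate}[label=(\roman*)]
    \item
      If $K$ is large, every quasi-$p$ group is the Galois group of a geometrically connected étale cover of $\A^1_K$.
      The same holds for every affine curve over $K$.
    \item
      Assume that $K$ is large, and consider an embedding problem with quasi-$p$ kernel $Q$ over an affine $K$-curve.
      If it has a weak solution whose decomposition group at some point at infinity normalizes a Sylow $p$-subgroup of $Q$, then it has a regular solution.
    \item
      The following are equivalent:
      \begin{itemize}
        \item every split embedding problem with quasi-$p$ kernel, over every affine $K$-curve, has a regular solution;
        \item the absolute Galois group of $K$ is a pro-$p$ group.
      \end{itemize}
      When they hold, non-split problems with quasi-$p$ kernel have regular solutions too.
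  \end{enumerate}
\end{theorem}

Section~\ref{sn:prelim} fixes the terminology and states the known results that we use.
The rest of the article is organized as follows:

\begin{itemize}
  \item
    Points (i) and (ii) (which are Corollary~\ref{cor:groups} and Theorem~\ref{thm:patching}) are proved in Section~\ref{sn:patching} by \emph{patching}.
    A cover given by Raynaud's theorem is placed on a disk around a closed point of large degree, which amounts to using all its Galois conjugates at once.
    Patching along conjugate disks is a standard device over large fields, cf. \cite{Pop96,MB01}.
    The ramification of all these conjugates is then sent to a single point at infinity by a Runge theorem for $p$-groups.
    This use of Runge approximation is due to Raynaud \cite{Ray94}, and was applied to embedding problems by Pop \cite{Pop95}.
    We need a version for twisted $p$-groups, and we only apply it near one point.
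  \item
    In Section~\ref{sn:projective}, we describe situations where the hypothesis of (ii) is automatic.
    This gives one implication in point (iii) (Theorem~\ref{thm:pro-p}), and the list of the finite quotients of $\pi_1(\A^1_K)$ when $K$ is large with projective absolute Galois group.
  \item
    The other implication in point (iii) (Theorem~\ref{thm:converse}) is proved in Section~\ref{sn:obstruction} using Heisenberg groups.
    The obstruction comes from the normalizers of wild inertia groups.
    It is of the same kind as the one found by Harbater and van der Put for varieties of higher dimension over an algebraically closed field \cite{HvdP02}.
\end{itemize}

The hypothesis of (ii) is sufficient, and we do not claim that it is necessary.
Our method also requires a large field: it does not decide whether every quasi-$p$ group occurs over $\A^1_{\F_p}$.

\section{Preliminaries}
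\label{sn:prelim}

In this section, we introduce embedding problems, translate them into the language of torsors, and recall three classical tools.

\subsection{Notation}

Throughout, $K$ is a field of characteristic $p$ with absolute Galois group $\Gal_K$.
If $G$ is a finite group, $p(G)$ is the subgroup generated by its Sylow $p$-subgroups.
It is normal and quasi-$p$.

The letter $U$ denotes a smooth geometrically connected affine curve over $K$, and $C$ is its regular compactification.
The \emph{points at infinity} are the closed points of $C \setminus U$.
We fix a geometric base point and write $\pi = \pi_1(U)$.
The geometric fundamental group is $\pibar = \ker(\pi \to \Gal_K)$.
For a closed point $x \in C$, we denote by $D_x \subseteq \pi$ a decomposition group at $x$.
It is the image of the absolute Galois group of the completion of $K(C)$ at $x$, and is defined up to conjugacy.
Torsors and cohomology groups of schemes are taken for the étale topology, and morphisms of profinite groups are continuous.

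\subsection{Embedding problems and torsors}
\label{subsn:ep}

\begin{definition}
  An \emph{embedding problem} over $U$ is a pair of surjective morphisms $\alpha : \pi \to \Gamma$ and $f : G \to \Gamma$, where $G$ is a finite group.
  Its \emph{kernel} is $Q = \ker(f)$, and it is \emph{split} if $f$ has a section.
  A \emph{weak solution} is a morphism $\psi : \pi \to G$ such that $f \circ \psi = \alpha$.
  It is a \emph{regular solution} if moreover $Q \subseteq \psi(\pibar)$.
\end{definition}

A regular solution is surjective.
When $\Gamma = 1$, regular solutions correspond to geometrically connected étale Galois covers of $U$ with group $Q$.

Fix a weak solution $\psi$, and let $T \to U$ be the associated $G$-torsor.
The group $\pi$ acts on $Q$ by conjugation through $\psi$.
This defines a finite étale group scheme $\cQ$ over $U$, whose pullback to $T$ is the constant group $Q$.
A $\cQ$-torsor $F$ is described by a cocycle $c : \pi \to Q$, and then
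\[
  \psi_F : \gamma \longmapsto c(\gamma)\psi(\gamma)
\]
is another weak solution, well defined up to conjugation by $Q$.
If the fiber of $F$ at a closed point $x \in U$ is a trivial torsor, then $\psi_F$ and $\psi$ are conjugate under $Q$ on $D_x$.

\begin{definition}
  A $\cQ$-torsor $F$ is \emph{full} if $F \times_U T$ has the same number of geometric connected components as $T$.
\end{definition}

We use the same word after extending the base field.

\begin{lemma}
  \label{lem:full}
  The torsor $F$ is full as soon as its pullback to one geometric connected component of $T$ is connected.
  If $F$ is full, then $\psi_F$ is a regular solution.
\end{lemma}

\begin{proof}
  The group $G$ permutes the geometric components of $T$ transitively, and it acts on $F \times_U T$ through the second factor.
  This gives the first claim.
  A geometric component of $T$ has fundamental group $\pibar \cap \ker(\psi)$.
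  On this group, $c$ is a morphism which coincides with $\psi_F$, and it is the monodromy morphism of the pullback of $F$.
  If $F$ is full, its image is therefore $Q$.
\end{proof}

\subsection{Three classical results}

A field is \emph{large} if every smooth curve over it which has a rational point has infinitely many.

\begin{theorem}[{\cite[Propositions 1.1 and 1.2]{Pop96}}]
  \label{thm:large}
  Assume that $K$ is large.
  Then every algebraic extension of $K$ is large, and every finitely generated $K$-subalgebra of $K((t))$ has a $K$-algebra morphism to $K$.
\end{theorem}

\begin{theorem}[\cite{Ray94}]
  \label{thm:raynaud}
  Every quasi-$p$ group is the Galois group of a connected étale cover of the affine line over $\overline{\F}_p$.
\end{theorem}

The third result is rigid patching.
Let $X$ be a smooth projective curve over a complete discretely valued field, and $S$ be a finite set of closed points of $X$.
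Let $X_1, \ldots, X_r$ be affinoid subdomains which cover $X^{\an}$.
Assume that no three of them meet, and that the intersections $X_{ij} = X_i \cap X_j$ avoid $S$ for $i \neq j$.
Denote by $U_i$ the scheme obtained by removing the points of $S$ from $\Spec\,\cO(X_i)$.

\begin{proposition}
  \label{prop:patching}
  The category of finite étale schemes over $X \setminus S$ is equivalent, by pullback, to the category of families of finite étale schemes $Y_i \to U_i$ equipped with isomorphisms $Y_i \simeq Y_j$ over $\Spec\,\cO(X_{ij})$ for $i<j$.
  In particular, torsors under a finite étale group scheme over $X \setminus S$ can be patched.
\end{proposition}

\begin{proof}
  By normalization, finite étale schemes over $X \setminus S$ (resp. $U_i$) correspond to normal schemes which are finite flat over $X$ (resp. $\Spec\,\cO(X_i)$) and étale outside $S$.
  Coherent algebras on the affinoids $X_i$ glue to coherent algebras on $X^{\an}$, and these correspond to coherent algebras on $X$ by rigid GAGA; see \cite[Section 4.2]{Har03b} or \cite[Chapter 4]{FvdP04}.
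  Flatness, normality and étaleness are read on completed local rings, which are the same in both settings.
\end{proof}

\section{The patching construction}
\label{sn:patching}

In this section, we prove points (i) and (ii) of Theorem~\ref{thm:main}.
By Lemma~\ref{lem:full}, the task is to construct a full $\cQ$-torsor.
We do so over $K((t))$ by cutting the curve into three pieces.
On the first one, which is the complement of a disk around a point at infinity, the torsor is trivial.
On the third one, which is a much smaller disk, it is connected (Subsection~\ref{subsn:disk}).
On the piece in between, it comes from a torsor under a $p$-group, whose boundary values can be chosen freely (Subsection~\ref{subsn:runge}).

\subsection{A connected cover of a disk}
\label{subsn:disk}

\begin{lemma}
  \label{lem:disk}
  Let $Q$ be a quasi-$p$ group.
  There is a finite field $\kappa$ with the following property.
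  For every complete discretely valued field $L \supseteq \kappa$, there is a $Q$-torsor $E$ over the Tate algebra $L\gen{y}$ such that:
  \begin{enumerate}[label=(\roman*)]
    \item for every finite extension $L'$ of $L$, the pullback of $E$ to $L'\gen{y}$ is connected;
    \item for every Sylow $p$-subgroup $P$ of $Q$, the pullback of $E$ to $L\gen{y,y^{-1}}$ is induced from a $P$-torsor.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Theorem~\ref{thm:raynaud} gives a connected $Q$-torsor over $\overline{\F}_p[x]$.
  Let $m$ be the prime-to-$p$ part of its ramification index at infinity, and let $E_0$ be its pullback along $x \mapsto x^m$.
  The monodromy group of $E_0$ is a normal subgroup of $Q$ of index dividing $m$.
  As $Q$ is quasi-$p$, the torsor $E_0$ is still connected.
  By Abhyankar's lemma, its inertia group at infinity is a $p$-group.

  Let $P$ be a Sylow $p$-subgroup of $Q$.
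  The inertia group has a fixed point on $Q/P$.
  So the smooth compactification of $E_0/P$ has a point above infinity where it is étale over $\PP^1$.
  Choose a finite field $\kappa$ over which the torsor $E_0$ and this point are defined.
  Then $E_0/P$ has a section over $\kappa((1/x))$, which means that $E_0$ is induced from a $P$-torsor over this field.
  The same follows for the conjugates of $P$.

  Let $t$ be a nonzero element of $L$ with $|t|<1$.
  Define $E$ as the pullback of $E_0$ along the morphism $\kappa[x] \to L\gen{y}$ given by $x \mapsto y/t$.
  The element $t/y$ is topologically nilpotent in $L\gen{y,y^{-1}}$.
  Hence the morphism $\kappa[x] \to L\gen{y,y^{-1}}$ factors through $\kappa((1/x))$, which proves (ii).

  For (i), it suffices to check connectedness over the smaller disk $|x| \leq 1$, whose algebra is $L'\gen{x}$.
  There, $E$ is the generic fiber of the pullback of $E_0$ to $\cO_{L'}\gen{x}$.
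  The algebra of this pullback is normal, so it contains the idempotents of its generic fiber.
  It is also complete, and its special fiber is connected because $E_0$ is geometrically connected.
  So its only idempotents are $0$ and $1$.
\end{proof}

\subsection{Runge approximation for twisted \texorpdfstring{$p$}{p}-groups}
\label{subsn:runge}

The next lemma is a form of the Runge theorem of \cite{Ray94} in which the group need not be constant.

\begin{lemma}
  \label{lem:runge}
  Let $K_0$ be a field of characteristic $p$, and $\cP$ be a finite étale group scheme over $K_0$ whose order is a power of $p$.
  Let $A$ be a $K_0$-algebra, $B$ be an affinoid algebra, and $A \to B$ be a ring morphism with dense image.
  Then the map $H^1(A,\cP) \to H^1(B,\cP)$ is surjective.
\end{lemma}

\begin{proof}
  First, let $\cV$ be a finite étale commutative group scheme over $K_0$ which is killed by $p$.
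  The sheaf $\cV \otimes_{\F_p} \cO$ is the vector bundle attached to a finite-dimensional $K_0$-vector space $M$.
  The Frobenius of $\cO$ induces a $p$-linear endomorphism $\varphi$ of this sheaf, and there is an Artin--Schreier exact sequence:
  \[
    0 \longrightarrow \cV \longrightarrow \cV \otimes \cO \xrightarrow{\ 1-\varphi\ } \cV \otimes \cO \longrightarrow 0.
  \]
  Vector bundles on affine schemes have no higher cohomology.
  Thus, for every $K_0$-algebra $R$, writing $M_R = M \otimes_{K_0} R$:
  \[
    H^1(R,\cV) = M_R/(1-\varphi)M_R,
    \qquad
    H^2(R,\cV) = 0.
  \]
  A basis of $M$ gives $M_B$ a complete norm, for which $\|\varphi(v)\| \leq \lambda \|v\|^p$ with $\lambda$ a constant.
  If $v$ is small enough, the series $\sum_{n \geq 0} \varphi^n(v)$ converges to a preimage of $v$ under $1-\varphi$.
  So $(1-\varphi)M_B$ is an open subgroup of $M_B$.
  Since $M_A$ has dense image in $M_B$, the lemma holds for $\cV$.

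  We now argue by induction on the order of $\cP$.
  If $\cP$ is nontrivial, so is the $p$-torsion subgroup $\cV$ of its center.
  Let $\xi \in H^1(B,\cP)$.
  By induction, its image in $H^1(B,\cP/\cV)$ comes from a class over $A$.
  Since $H^2(A,\cV)=0$, this class lifts to some $\eta \in H^1(A,\cP)$.
  The classes $\eta_B$ and $\xi$ have the same image in $H^1(B,\cP/\cV)$, so they differ by the action of an element of $H^1(B,\cV)$.
  This element comes from $H^1(A,\cV)$ by the first part of the proof.
  Letting a preimage act on $\eta$, we obtain a preimage of $\xi$.
\end{proof}

\subsection{Proof of the theorem}

\begin{theorem}
  \label{thm:patching}
  Assume that $K$ is large.
  Let $\psi$ be a weak solution of an embedding problem over $U$ with quasi-$p$ kernel $Q$.
  Assume that there is a point at infinity $\infty$ such that $\psi(D_\infty)$ normalizes a Sylow $p$-subgroup of $Q$.
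  Let $\Sigma$ be a finite set of closed points of $U$.
  Then there is a regular solution which is conjugate to $\psi$ under $Q$ on each of the groups $D_x$, for $x \in \Sigma$.
\end{theorem}

\begin{proof}
  Let $T$ and $\cQ$ be as in Subsection~\ref{subsn:ep}.
  By Lemma~\ref{lem:full}, it is enough to find a full $\cQ$-torsor whose fibers above $\Sigma$ are trivial.

  \begin{itemize}
    \item
      \textbf{Step 1: The neighborhood of $\infty$}

      Replacing $K$ by its perfect closure changes neither $\pi$ nor the subgroups $\pibar$ and $D_x$, and the field remains large.
      So we assume that $K$ is perfect, and $C$ is then smooth.
      Let $K'$ be the residue field of $\infty$ and $z$ be a uniformizer, so that the completed local ring of $C$ at $\infty$ is $K'[[z]]$.
      The hypothesis means that the pullback of $\cQ$ to $K'((z))$ has a subgroup scheme $\cP$ whose geometric fiber is a Sylow $p$-subgroup of $Q$.

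      Let $k = K((t))$, $k' = K'((t))$ and $X = C_k$.
      For the model $C \times_K \Spec\,K[[t]]$, the points of $X^{\an}$ which specialize to $\infty$ form the open unit disk over $k'$ with coordinate $z$.
      Let $\Delta$ be the closed subdisk $|z| \leq |t|$.
      Its only point outside $U_k$ is $z=0$.
      The algebra $\cO(\Delta) = k'\gen{z/t}$ contains $K'[[z]]$, so the morphism $\Spec\,\cO(\Delta)[1/z] \to U$ factors through $\Spec\,K'((z))$.
      In particular, $\cP$ gives a subgroup scheme of $\cQ$ over $\cO(\Delta)[1/z]$.

    \item
      \textbf{Step 2: A small disk with many constants}

      Choose a finite separable extension $L$ of $k'$ which contains the field $\kappa$ of Lemma~\ref{lem:disk}, and such that $T$ has an $L$-point above the point $z = t^2$ of $\Delta$.
      Since $T \to U$ is étale, $T$ also has an $L$-point above every $a \in L$ close enough to $t^2$.
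      Choose such an element $a$ with:
      \[
        |a-t^2| < |t|^2
        \qquad \text{and} \qquad
        k'(a) = L.
      \]
      For instance, take $a = t^2 + t^N\theta$ where $\theta$ is a primitive element and $N$ is large.

      Let $h \in k'[z]$ be the minimal polynomial of $a$.
      The finite morphism $h : \A^1_{k'} \to \A^1_{k'}$ is étale above $0$, where its fiber is $\Spec(L)$.
      The local rings of a rigid space are henselian.
      Therefore, if $b \in k^{\times}$ is small enough, the affinoid $X_3 = \{ |h| \leq |b| \}$ has the following properties:
      \begin{itemize}
        \item it is contained in the region $|z-t^2|<|t|^2$ of $\Delta$;
        \item its algebra is $L\gen{y}$, where $y = h/b$;
        \item the torsor $T$ has a section over it.
      \end{itemize}
      We fix such a section.
      It identifies $\cQ$ with the constant group $Q$ over $X_3$.
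      Since $X_3$ is connected, it also identifies $\cP$ with a Sylow $p$-subgroup $P$ of $Q$.

    \item
      \textbf{Step 3: The three pieces}

      Let $X_1$ be the complement in $X^{\an}$ of the open subdisk $|z|<|t|$ of $\Delta$.
      It is affinoid: if $g \in K(C)$ has a pole of order $n>0$ at $\infty$ and no other pole, then $X_1 = \{ |g| \leq |t|^{-n} \}$.
      Let $X_2$ be the subdomain $|h| \geq |b|$ of $\Delta$.
      The affinoids $X_1, X_2, X_3$ cover $X^{\an}$, and:
      \[
        X_{12} = \{ |z| = |t| \},
        \qquad
        X_{23} = \{ |y| = 1 \},
        \qquad
        X_{13} = \emptyset.
      \]
      Proposition~\ref{prop:patching} applies with $S = X \setminus U_k$.
      We let:
      \[
        A = \cO(X_2)[1/z],
        \qquad
        B = \cO(X_{12}) \times \cO(X_{23}).
      \]
      Note that $U_2 = \Spec(A)$.

      We claim that $A$ has dense image in $B$.
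      Consider $u = t^2/z \in A$.
      We have $|u|<1$ on $X_{12}$ and $|u-1|<1$ on $X_{23}$.
      As the characteristic is $p$, the sequence $u^{p^n}$ converges in $B$ to the idempotent $(0,1)$.
      So it suffices to check density in each factor separately.
      This holds because $k'[z,1/z]$ is dense in $\cO(X_{12})$ and $k'[z,1/h]$ is dense in $\cO(X_{23})$.

    \item
      \textbf{Step 4: A full torsor over $K((t))$}

      Let $E$ be the $Q$-torsor over $X_3$ given by Lemma~\ref{lem:disk}.
      We see it as a $\cQ$-torsor.
      Over $X_{23}$, it is induced from a $\cP$-torsor $E'$.
      Apply Lemma~\ref{lem:runge} with $K_0 = K'((z))$.
      We obtain a $\cP$-torsor over $A$ which is trivial over $X_{12}$ and isomorphic to $E'$ over $X_{23}$.
      Let $F_2$ be the $\cQ$-torsor that it induces.

      By Proposition~\ref{prop:patching}, the trivial torsor over $U_1$, the torsor $F_2$ over $U_2$ and the torsor $E$ over $U_3$ patch into a $\cQ$-torsor $F$ over $U_k$.
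      The points of $\Sigma$ give points of $X_1$, so the fibers of $F$ above them are trivial.

      We check that $F$ is full.
      Let $L'$ be a finite extension of $L$ such that the connected components of $T_{L'}$ are geometrically connected.
      The section fixed in Step 2 gives an $L'$-morphism from $\Spec\,L'\gen{y}$ to one of these components $T_0$.
      The pullback of $F$ to $T_0$ is a $Q$-torsor, and its further pullback to $L'\gen{y}$ is that of $E$, which is connected.
      So the pullback of $F$ to $T_0$ is connected.
      This remains true after any finite extension of $L'$.
      By Lemma~\ref{lem:full}, the torsor $F$ is full.

    \item
      \textbf{Step 5: Specialization}

      The torsor $F$ and its sections above $\Sigma$ are defined over a finitely generated $K$-subalgebra $R$ of $k$.
      Let $F_R$ be the corresponding $\cQ$-torsor over $U_R$.
      The number of geometric connected components of the fibers of $F_R \times_U T \to \Spec(R)$ is constant over a dense open subset \cite[9.7.8]{EGA}.
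      After inverting a nonzero element of $R$, we may thus assume that all the specializations of $F_R$ are full.
      By Theorem~\ref{thm:large}, there is a $K$-algebra morphism $R \to K$.
      The resulting torsor over $U$ is full and has trivial fibers above $\Sigma$.
      \qedhere
  \end{itemize}
\end{proof}

\begin{corollary}
  \label{cor:groups}
  Assume that $K$ is large, and let $Q$ be a quasi-$p$ group.
  \begin{enumerate}[label=(\roman*)]
    \item
      There is a geometrically connected étale Galois cover of $U$ with group $Q$.
      It can be chosen totally split above any given finite set of closed points of $U$.
    \item
      Let $\gamma : \Gal_K \to Q$ be a morphism whose image normalizes a Sylow $p$-subgroup.
      There is a geometrically connected $Q$-torsor over $\A^1_K$ whose fiber at $0$ is the torsor defined by $\gamma$.
  \end{enumerate}
\end{corollary}

\begin{proof}
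  Apply Theorem~\ref{thm:patching} with $\Gamma = 1$.
  For (i), take $\psi$ trivial.
  For (ii), take $\Sigma = \{0\}$ and let $\psi$ be the composite of $\pi \to \Gal_K$ and $\gamma$.
\end{proof}

\begin{example}
  Every finite simple group of order divisible by $p$ is the group of a geometrically connected étale cover of the affine line over $\F_p((s))$.
  The same is true over every infinite algebraic extension of $\F_p$, since these fields are large by the Weil bounds.
  Applying Corollary~\ref{cor:groups} to the powers of the group, we get arbitrarily many such covers which are geometrically linearly disjoint.
\end{example}

\begin{remark}
  Suppose that an embedding problem has a weak solution $\psi$ whose inertia group at $\infty$ contains a Sylow $p$-subgroup $P$ of $Q$.
  Then $P$ is the intersection of $Q$ with the wild inertia group, so it is normalized by $\psi(D_\infty)$.
  The hypothesis of Theorem~\ref{thm:patching} is thus necessary for the existence of solutions of this kind.
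\end{remark}

\section{Fields with projective Galois group}
\label{sn:projective}

In this section, we give two cases where Theorem~\ref{thm:patching} applies for group-theoretic reasons.
Both rely on the Frattini argument: if $P$ is a Sylow $p$-subgroup of the kernel of a surjection $G \to \Gamma$, then the normalizer $N_G(P)$ surjects onto $\Gamma$.
Consequently, a morphism from a projective profinite group to $\Gamma$ lifts to $N_G(P)$.
Recall that a profinite group is projective if and only if its cohomological dimension is at most $1$.

\subsection{Arbitrary affine curves}

\begin{theorem}
  \label{thm:pro-p}
  If $\Gal_K$ is a pro-$p$ group, then every embedding problem over $U$ with quasi-$p$ kernel has a regular solution.
\end{theorem}

\begin{proof}
  A field whose absolute Galois group is a pro-$p$ group is large \cite{CT00,Jar03}.
  We check that $\pi$ is projective.
  If $U' \to U$ is a connected finite étale cover, then $H^2(\pi_1(U'),\F_p)$ injects into $H^2(U',\F_p)$, which vanishes by the Artin--Schreier sequence.
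  So $\mathrm{cd}_p(\pi) \leq 1$.
  Let $\ell \neq p$ be a prime.
  Affine curves over a separably closed field have no $\F_\ell$-cohomology in degree $2$, so the same argument gives $\mathrm{cd}_\ell(\pibar) \leq 1$.
  Since $\mathrm{cd}_\ell(\Gal_K)=0$, we get $\mathrm{cd}_\ell(\pi) \leq 1$.

  The embedding problem thus has a weak solution with values in $N_G(P)$, to which Theorem~\ref{thm:patching} applies.
\end{proof}

In particular, over such a field, a finite group $G$ is a quotient of $\pi_1(U)$ if and only if $G/p(G)$ is.

\subsection{The affine line}

\begin{theorem}
  \label{thm:line}
  Assume that $K$ is large and that $\Gal_K$ is projective.
  A finite group $G$ is a quotient of $\pi_1(\A^1_K)$ if and only if $G/p(G)$ is a Galois group over $K$.
  In that case, one can require the geometric monodromy group to be $p(G)$.
\end{theorem}

\begin{proof}
  If $\pi$ surjects onto $G$, the image of $\pibar$ is quasi-$p$, hence contained in $p(G)$.
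  So $G/p(G)$ is a quotient of $\Gal_K$.
  Conversely, a surjection $\Gal_K \to G/p(G)$ lifts to $N_G(P)$, where $P$ is a Sylow $p$-subgroup of $G$.
  Composing with $\pi \to \Gal_K$, we obtain an embedding problem with kernel $p(G)$ and a weak solution as in Theorem~\ref{thm:patching}.
\end{proof}

\begin{example}
  The field $K = \overline{\F}_p((s))$ satisfies these assumptions.
  Its Galois groups of order prime to $p$ are exactly the cyclic ones.
  So the finite quotients of $\pi_1(\A^1_K)$ are the groups $G$ such that $G/p(G)$ is cyclic.
\end{example}

\section{An obstruction at infinity}
\label{sn:obstruction}

In this section, we show that Theorem~\ref{thm:pro-p} fails over every other field, even for split problems.
We first construct a group in which wild ramification is incompatible with a given tame behavior (Subsection~\ref{subsn:groups}), and then impose this behavior at both ends of $\Gm$ (Subsection~\ref{subsn:counter}).

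\subsection{The groups}
\label{subsn:groups}

Fix a prime $\ell \neq p$.
Let $P = \Z/p\Z$, let $M$ be the augmentation ideal of $\F_\ell[P]$, and let $M^*$ be its dual.
These $P$-modules are semisimple and have no nonzero invariants.
Let $V$ be the Heisenberg group $M \times M^* \times \F_\ell$, with product:
\[
  (m,\lambda,e)(m',\lambda',e') = \big(m+m',\ \lambda+\lambda',\ e+e'+\lambda(m')\big).
\]
The group $P$ acts on $V$ through the first two coordinates.
Let $Q = V \rtimes P$.
The last coordinate defines a central subgroup $Z$ of $Q$, equal to $[V,V]$.

The normal closure of $P$ in $Q$ surjects onto $Q/Z = (M \oplus M^*) \rtimes P$, and therefore contains $[V,V]$.
So $Q$ is quasi-$p$.
The Sylow $p$-subgroups of $Q/Z$ have order $p$, and they are self-normalizing because $(M \oplus M^*)^P = 0$.

Choose $m_0 \in M$ and $\lambda_0 \in M^*$ with $\lambda_0(m_0)=1$.
Let $\Gamma = \F_\ell m_0 \oplus \F_\ell \lambda_0$, and let $H$ be its preimage in $V$, which is nonabelian of order $\ell^3$.
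We define the central product:
\[
  G = (Q \times H) \big/ \{ (e,e^{-1}) \mid e \in Z \}.
\]
It contains $Q$ and $H$ as commuting normal subgroups, with $G/Q = \Gamma$ and $G/H = Q/Z$.

\begin{lemma}
  \label{lem:split}
  The surjection $G \to \Gamma$ has a section.
\end{lemma}

\begin{proof}
  The formula $\iota(m,\lambda,e) = (m,-\lambda,-e)$ defines a morphism $H \to V$ which is the inversion on $Z$.
  So the morphism $H \to G$ given by $v \mapsto (\iota(v),v)$ is trivial on $Z$, and it induces a section.
\end{proof}

\subsection{Embedding problems without regular solutions}
\label{subsn:counter}

\begin{proposition}
  \label{prop:counter}
  Assume that $K$ contains the $\ell$-th roots of unity and an element $a$ which is not an $\ell$-th power.
  Let $U = \Spec\,K[x,1/x]$, let $\chi_x, \chi_a : \pi \to \F_\ell$ be the Kummer characters of $x$ and $a$, and let
  \[
    \alpha = \chi_x m_0 + \chi_a \lambda_0 : \pi \longrightarrow \Gamma.
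  \]
  Then the split embedding problem defined by $\alpha$ and $G \to \Gamma$ has no regular solution.
\end{proposition}

\begin{proof}
  Let $D$ be the decomposition group at $0$ or at $\infty$.
  The classes of $x$ and $a$ are independent modulo $\ell$-th powers in both completions, so $\alpha(D) = \Gamma$.

  We first show that $\alpha|_D$ does not lift to a morphism $\theta : D \to H$.
  Such a lift would be tame.
  The image of the inertia group would be generated by an element $\tau$ of the form $(jm_0,0,e)$ with $j \neq 0$, and in particular $\tau^\ell = 1$.
  The group $D$ acts on tame inertia by the cyclotomic character, which is trivial modulo $\ell$.
  So $\tau$ would be central in $\theta(D)$.
  But $\theta(D)$ contains a lift of $\lambda_0$, which does not commute with $\tau$.

  Now let $\psi : \pi \to G$ be a weak solution, and let $\beta : \pi \to Q/Z$ be its composite with $G \to G/H$.
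  Suppose that $\beta$ is nontrivial on the wild inertia subgroup of $D$.
  The image of this subgroup is a Sylow $p$-subgroup of $Q/Z$, and it is normal in $\beta(D)$.
  As it is self-normalizing, it is equal to $\beta(D)$.
  Since $Z$ has order prime to $p$, the morphism $\beta|_D$ lifts to a morphism $\tilde\beta : D \to Q$.
  The map $\sigma \mapsto \tilde\beta(\sigma)^{-1}\psi(\sigma)$ takes its values in $H$, and it is a morphism because $Q$ and $H$ commute.
  It lifts $\alpha|_D$, which is impossible.

  Hence $\beta$ is tame at $0$ and at $\infty$.
  The geometric tame fundamental group of $\Gm$ is procyclic, so $\beta(\pibar)$ is cyclic.
  If $\psi$ were regular, $\beta(\pibar)$ would be the nonabelian group $Q/Z$.
\end{proof}

Together with Theorem~\ref{thm:pro-p}, the following result completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}
  \label{thm:converse}
  If $\Gal_K$ is not a pro-$p$ group, there is a split embedding problem with quasi-$p$ kernel over $\Spec\,K[x,1/x]$ which has no regular solution.
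\end{theorem}

\begin{proof}
  For some prime $\ell \neq p$, a finite separable extension $K'$ of $K$ has a cyclic extension of degree $\ell$.
  This remains true after adjoining the $\ell$-th roots of unity.
  By Kummer theory, we may assume that $K'$ satisfies the hypotheses of Proposition~\ref{prop:counter}.

  Let $U = \Spec\,K[x,1/x]$ and $n = [K':K]$.
  The group $\pi' = \pi_1(U_{K'})$ is an open subgroup of index $n$ of $\pi$, and it contains $\pibar$.
  Let $\alpha : \pi' \to \Gamma$ be the morphism of Proposition~\ref{prop:counter}.
  Choose coset representatives for $\pi/\pi'$, the first of which is $1$.
  They define the induced morphism $\alpha_1 : \pi \to \Gamma \wr \mathfrak{S}_n$.
  The subgroup $\pi'$ fixes the first index, and the first coordinate of $\alpha_1|_{\pi'}$ is $\alpha$.

  Let $\Gamma_1$ be the image of $\alpha_1$, and $G_1$ be its preimage in $G \wr \mathfrak{S}_n$.
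  The surjection $G_1 \to \Gamma_1$ is split by Lemma~\ref{lem:split}, and its kernel $Q^n$ is quasi-$p$.
  Suppose that $\psi_1$ is a regular solution of this embedding problem.
  The first coordinate of $\psi_1|_{\pi'}$ is a morphism $\psi : \pi' \to G$ which lifts $\alpha$.
  Since $\psi_1(\pibar)$ contains $Q^n$, the group $\psi(\pibar)$ contains $Q$.
  This contradicts Proposition~\ref{prop:counter}.
\end{proof}

\begin{example}
  The same groups show that the hypothesis on $\gamma$ in Corollary~\ref{cor:groups}~(ii) cannot be dropped, although no such hypothesis is needed for branched covers \cite{CT00,MB01}.
  Let $K$ be the large field $\overline{\F}_p((s_1))((s_2))$, and consider:
  \[
    \gamma = \chi_{s_1} m_0 + \chi_{s_2} \lambda_0 : \Gal_K \longrightarrow \Gamma \subseteq Q/Z.
  \]
  The obstruction to lifting $\gamma$ to $Q$ is, up to sign, the cup product $\chi_{s_1} \cup \chi_{s_2}$, which is nonzero in $H^2(K,\F_\ell)$.

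  Suppose that $\gamma$ is the fiber at $0$ of a geometrically connected $Q/Z$-torsor over $\A^1_K$.
  The obstruction to lifting this torsor to $Q$ lies in $H^2(\A^1_K,\F_\ell) = H^2(K,\F_\ell)$, so it is the same class.
  The torsor is wildly ramified at infinity.
  As in the proof of Proposition~\ref{prop:counter}, its decomposition group there has order $p$, so the obstruction vanishes over $K((1/x))$.
  This is absurd, since $H^2(K,\F_\ell)$ injects into $H^2(K((1/x)),\F_\ell)$.
\end{example}

\end{document}
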